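\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,times,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\Ep}{\mathbb{E}_{\psi}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sums}{\sideset{}{^*}\sum}

\title[Non-vanishing Along Bounded Averages]{Non-vanishing of Dirichlet $L$-functions Along Averages of Bounded Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a majority of central Dirichlet $L$-values are non-zero in almost all families of large but bounded size. There is an absolute constant $c>0$ such that, given any $K$ primitive characters $\psi$, all but a proportion $\mathcal{O}(1/K)$ of the primitive characters $\chi$ satisfy $L(\frac12,\chi\psi)\neq0$ for at least $(\frac12+c)K$ of the $\psi$. As an application, for almost every individual modulus $q$, the non-vanishing proportion exceeds the value $\frac12$ known under the Generalized Riemann Hypothesis. We reach $\frac12-\varepsilon$ with classical tools. To pass $\frac12$, we also use the recently established zero-free half-plane for Dirichlet $L$-functions.
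\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
A conjecture going back to Chowla \cite{C} predicts that $L(\frac12,\chi)\ne0$ for every Dirichlet character $\chi$. What one can prove is that a certain proportion of a family does not vanish. Progress is therefore measured in two ways: by how large the proportion is, and by how small the family can be made.

For the primitive characters to one large modulus $q$, a positive proportion was first obtained by Balasubramanian and Murty \cite{BM}. Iwaniec and Sarnak \cite{IS} reached $\frac13$. After work of Bui \cite{Bui} and Qin--Wu \cite{QW}, the record for general $q$ is $\frac38$, due to Durkan and Pearce-Crump \cite{DP}. For prime $q$, Khan, Mili\'cevi\'c and Ngo \cite{KMN2} obtained $\frac5{13}$. The Generalized Riemann Hypothesis (GRH) gives $\frac12$; see \cite{BM,Si}.

If one also averages over $q\asymp Q$, then $\frac12$ is known unconditionally; see Iwaniec--Sarnak \cite{IS}, Conrey--Iwaniec--Soundararajan \cite{CIS2} and the corrected version of Pratt \cite{P}. \v{C}ech and Matom\"aki \cite{CM} showed that a wide class of mollifiers cannot do better. Under GRH, Drappeau, Pratt and Radziwi{\l}{\l} \cite{DPR} obtained $\frac12+\frac{25}{2236}$. These results concern a family of about $Q^2$ characters. Basak \cite{Ba} shortened the average to $Q^{2-\eta}$ characters, for small $\eta$, by placing $q$ in a short interval and a progression. He retained a proportion close to $\frac12$ unconditionally, and above $\frac12$ under GRH. Smaller proportions are known in Galois orbits \cite{KMN1} and in thin subgroups \cite{MS}, whose sizes are still powers of the conductor.

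In this paper we shorten the average to a bounded number of characters. Our families are the translates $\{\chi\psi:\psi\in\Psi\}$ of an arbitrary finite set $\Psi$. As in the work of Matom\"aki and Radziwi{\l}{\l} \cite{MR} on very short intervals, we allow a small exceptional set of translates.

\subsection{Main Results}
The product $\chi\psi$ need not be primitive, but this has no effect on vanishing at the central point.

\begin{thm}\label{T1}
For every $\varepsilon>0$ there is a constant $C(\varepsilon)$ with the following property. Let $\Psi$ be any set of $K$ primitive Dirichlet characters, and let $Q$ be sufficiently large in terms of $\Psi$ and $\varepsilon$. Then all but at most $C(\varepsilon)Q^2/K$ primitive characters $\chi$ of conductor at most $Q$ satisfy
\[
\#\{\psi\in\Psi: L(\tfrac12,\chi\psi)\neq0\}\ge(\tfrac12-\varepsilon)K.
\]
\end{thm}

The next two results pass $\frac12$. Their proofs use one further input, the zero-free half-plane $\operatorname{Re}s>\frac78$ established in the recent preprint \cite{O} (see Lemma \ref{QRH}). Any fixed zero-free half-plane would serve equally well.

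\begin{thm}\label{T2}
There are absolute constants $c,C>0$ with the following property. Let $\Psi$ be any set of $K$ primitive Dirichlet characters, and let $Q$ be sufficiently large in terms of $\Psi$. Then all but at most $CQ^2/K$ primitive characters $\chi$ of conductor at most $Q$ satisfy
\[
\#\{\psi\in\Psi: L(\tfrac12,\chi\psi)\neq0\}\ge(\tfrac12+c)K.
\]
\end{thm}

The primitive characters to a typical modulus split into small families of this kind. This lets us remove the average over $q$ for almost all moduli.

\begin{thm}\label{T3}
Let $c$ be as in Theorem \ref{T2}. For all but $o(Q)$ moduli $q\le Q$ with $q\not\equiv2\bmod4$, we have $L(\frac12,\chi)\ne0$ for a proportion at least $\frac12+\frac c2$ of the primitive characters $\chi\bmod q$.
\end{thm}

\begin{rem}
No structure is required of $\Psi$. It may be a group, a Galois orbit, or the first $K$ characters ordered by conductor. Summing over $\chi$ or $q$, we also see that the proportion in the full family exceeds $\frac12$ without GRH.
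\end{rem}

\begin{rem}
The constant $c$ is very small and we have not computed it, so we remain far from Chowla's conjecture. Our theorems also say nothing about a prescribed $\chi$ or $q$, whereas those of \cite{Ba} hold for every interval and progression in their range.
\end{rem}

\subsection{Outline of the Proofs}
We use the two-piece mollifier of Michel and VanderKam \cite{MV}, and show that its moments over the family $\chi\Psi$ have variance $\mathcal{O}(1/K)$ as $\chi$ varies. The usual difficulty with this mollifier is a cross term containing the root number, which leads to Kloosterman sums. In the variance, only the quotient of the root numbers of $\chi\psi_1$ and $\chi\psi_2$ occurs, and the large Gauss sums cancel. What remains can be treated by a version of the asymptotic large sieve of Conrey, Iwaniec and Soundararajan \cite{CIS1}, which we prove below. Radziwi{\l}{\l} and Yang \cite{RY} earlier used small factors of the modulus against a root number, in a first moment.

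For Theorem \ref{T2} we show that the inequality behind the mollifier method cannot be close to an equality. This is in the spirit of the criteria in \cite{CM}. The test function contains a short sum over primes, and the resulting moment is slightly too long for us. The part that we cannot evaluate is confined to a small range of the variables, and we remove it by a truncation argument.

\subsection{Structure of the Paper}
Section \ref{S2} sets up the mollified moments and states the key lemma. Section \ref{S3} treats the diagonal terms and the functional equation, and Section \ref{S4} the off-diagonal terms. We prove Theorem \ref{T1} in Section \ref{S5}, and Theorems \ref{T2} and \ref{T3} in Section \ref{S6}.

\subsection{Notations}
\begin{itemize}
\item We put $\cL=\log Q$ and $\e(\alpha)=\exp(2\pi i\alpha)$. For real $\alpha$, $\|\alpha\|$ is the distance to the nearest integer. For a sequence or a Dirichlet polynomial, $\|\cdot\|_2$ is the $\ell^2$-norm of the coefficients.
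\item A starred sum runs over primitive characters or reduced residues. There are $\varphi^*(q)$ primitive characters modulo $q$. We write $c_q(n)$ for the Ramanujan sum and $\tau$ for the divisor function.
\item The notation $d\mid R^\infty$ means that every prime factor of $d$ divides $R$, and $(q,R^\infty)$ is the largest such divisor of $q$.
\item All $o(1)$ terms refer to $Q\to\infty$ with everything else fixed. Implied constants may depend on $\Psi$ and on all weights in Sections \ref{S3} and \ref{S4}. Elsewhere they are absolute unless indicated, with $Q$ large in terms of everything else. In estimates, $\varepsilon$ is arbitrarily small and $A$ is arbitrarily large.
\end{itemize}

\section{Proofs of Theorems \ref{T1} and \ref{T2}: Initial Setup}\label{S2}
\subsection{The Mollifier}
We may assume that $K$ is large, since the theorems are otherwise trivial. Let $R$ be the product of the conductors in $\Psi$. Throughout, $\theta$ is the primitive character inducing $\chi\psi$, so that $\theta(n)=\chi(n)\psi(n)$ for $(n,R)=1$. Let $L_R(s,\theta)$ be $L(s,\theta)$ with the Euler factors at $p\mid R$ removed. For $w,F\in C_c^\infty(\mathbb R)$, put
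\[
A_w(\theta)=\sum_{(n,R)=1}\frac{\theta(n)}{\sqrt n}\,w\Big(\frac{\log n}{\cL}\Big),\qquad
M_F(\theta)=\sum_{(n,R)=1}\frac{\mu(n)\theta(n)}{\sqrt n}\,F\Big(\frac{\log n}{\cL}\Big).
\]
Let $0<x<10^{-3}$ be a constant to be chosen later. Fix a smooth $v_0\ge0$ supported in $[1,2]$ with $\int v_0(u)\dd u/u=1$, and put
\[
v(u)=v_0(u/x),\qquad P(\theta)=\sum_p\frac{\theta(p)}{\sqrt p}\,v\Big(\frac{\log p}{\cL}\Big).
\]
Let $\delta=x^8$. Choose a real $F_1\in C_c^\infty(\mathbb R)$ with $F_1(t)=1-2t$ on $[0,\frac12-4\delta]$, $F_1(t)=0$ for $t\ge\frac12-\delta$, and $|F_1'|\le3$. Define
\begin{equation}\label{XW}
X=L_R(\tfrac12,\theta)M_{F_1}(\theta),\qquad W=1-\tfrac14(X+\overline X).
\end{equation}
Write $\Ep$ for the average over $\psi\in\Psi$. Since $W=1$ when the central value vanishes, the proportion of vanishing in $\chi\Psi$ is at most $\Ep W^2$.

\subsection{Averages and Stability}
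Fix a smooth $\Phi$ with $\one_{[1,2]}\le\Phi\le\one_{[1/2,3]}$. Choose $B$ so that the sum of $1/q_0$ over $q_0\mid R^\infty$ with $q_0>B$ is at most $1/K$, and put
\[
\langle g\rangle=\frac1{Q^2}\sum_{(q,R^\infty)\le B}\Phi\Big(\frac qQ\Big)\frac q{\varphi(q)}\sums_{\chi\bmod q}g(\chi).
\]
The restriction on $q$ omits $\mathcal O(Q^2/K)$ characters, so $\langle1\rangle\asymp1$. By dyadic summation, it suffices in Theorems \ref{T1} and \ref{T2} to show that the indicator function of the exceptional $\chi$ has average $\mathcal O(1/K)$.

Let $\cY$ be a function of $\theta$, which may depend on $Q$ and $R$. We call $\cY$ \emph{stable with mean $m(\cY)$} if $\cY=\cY_1+\cY_2$, where
\[
\big\langle|\Ep\cY_1-m(\cY)|^2\big\rangle\le C_{\cY}/K+o(1),\qquad\big\langle\Ep|\cY_2|\big\rangle=o(1),
\]
and the constants $m(\cY)$, $C_{\cY}$ do not depend on $\Psi$ or $Q$. Stability is preserved by conjugation and by fixed linear combinations. By the inequalities of Chebyshev and Cauchy--Schwarz, a stable function satisfies
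\begin{align}
\big\langle\one_{|\Ep\cY-m(\cY)|>\delta}\big\rangle&\ll_{\cY,\delta}1/K,\label{Cheb}\\
\langle\Ep\cY\rangle/\langle1\rangle&=m(\cY)+\mathcal O_{\cY}(K^{-1/2}).\label{Glob}
\end{align}
As $K$ may be taken arbitrarily large, \eqref{Glob} allows us to compute or bound $m(\cY)$ from the full average.

\subsection{The Mollified Moments}
By a \emph{monomial} we mean a product $G$, possibly empty, of factors of the types $A_w$, $M_F$ and $P$. The \emph{length} of such a factor is the least $\ell\ge0$ such that its weight $w$, $F$ or $v$ vanishes on $(\ell,\infty)$. Lengths add in products. Let $k(G)$ be the number of $M$-factors of $G$ minus the number of its $A$-factors.

A pair $(G,H)$ of monomials is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] The product $GH$ has at most two $A$-factors, two $M$-factors and six $P$-factors. Each $M$-factor has length less than $\frac12$.
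\item[(A2)] The $A$-factors of $G$, together with all the $P$-factors of $GH$, have total length less than $1$. The same holds with the $A$-factors of $H$.
\item[(A3)] The length of $GH$ is less than $2$. If a $P$-factor occurs, it is less than $2-2x$.
\end{itemize}
Let $\omega_0(\theta)$ be the root number of $L(s,\theta)$, and let
\[
\omega=\omega(\theta)=\omega_0(\theta)\prod_{p\mid R}\frac{1-\theta(p)p^{-1/2}}{1-\overline\theta(p)p^{-1/2}}.
\]
The following is our key lemma. The constant $[G,H]$ is the limit of the diagonal terms, and is defined in Lemma \ref{Diag}.

\begin{lem}\label{Key}
Let $G,H$ be monomials with $k(G)=-k(H)=k$.
\begin{itemize}
\item[(i)] If $k=0$ and both $(G,1)$ and $(H,1)$ are admissible, then $\langle G(\theta)\overline{H(\theta)}\rangle=[G,H]\langle1\rangle+o(1)$ for each $\psi\in\Psi$.
\item[(ii)] If $(G,H)$ is admissible, then $\omega^kG\overline H$ is stable. Its mean is $[G,H]$ if $k=0$, and $0$ otherwise.
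\end{itemize}
\end{lem}

We prove this in Section \ref{S5}. The zero-free half-plane is needed only when a $P$-factor occurs.

\section{The Diagonal Terms and the Functional Equation}\label{S3}
\subsection{The Diagonal Terms}
Given $q\le3Q$, let $f$ be the random completely multiplicative function that vanishes at the primes dividing $qR$, and whose other prime values are independent and uniform on the unit circle. We write $\mathbf E$ for expectation. Let $\lambda_1\ne\lambda_2$ be fixed primitive characters whose conductors divide $R^\infty$. For functions $h,h'$ of two variables, put
\[
\fB(h,h')=h(0,0)h'(0,0)+\int_0^\infty\!\!\int_0^\infty(\partial_a-\partial_t)h(a,t)\cdot(\partial_a-\partial_t)h'(a,t)\dd a\dd t.
\]

\begin{lem}\label{Diag}
Let $k(G)=-k(H)=k$. The following hold uniformly in $q\le 3Q$.
\begin{itemize}
\item[(i)] If $k=0$, then $\mathbf E\,G(\lambda_1f)\overline{H(\lambda_1f)}$ tends to a limit $[G,H]$ depending only on the weights.
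\item[(ii)] The expectation $\mathbf E\,G(\lambda_1f)H(\lambda_2f)\overline{H(\lambda_1f)G(\lambda_2f)}$ tends to $|[G,H]|^2$ if $k=0$, and to $0$ otherwise.
\item[(iii)] For real weights, with $h(a,t)=w(a)F(t)$ and $h'(a,t)=\widetilde w(a)\widetilde F(t)$, we have
\begin{align*}
[A_wM_F,A_{\widetilde w}M_{\widetilde F}]&=\fB(h,h'),\\
[A_wM_FP,A_{\widetilde w}M_{\widetilde F}]&=\int v(u)\,\fB\big(h,\,h'(\cdot+u,\cdot)-h'(\cdot,\cdot+u)\big)\frac{\dd u}u.
\end{align*}
\end{itemize}
\end{lem}

\begin{proof}
We follow the Fourier treatment of smooth sieve weights in \cite[Appendix D]{GT}. Write each weight as $w(u)=\int w^\flat(y)e^{-(1+iy)u}\dd y$, with $w^\flat$ rapidly decreasing. Then
\[
A_w(\lambda f)=\int w^\flat(y)\prod_{p\le Q^{\cL}}\Big(1-\frac{\lambda(p)f(p)}{p^{1/2+s/\cL}}\Big)^{-1}\dd y,\qquad s=1+iy,
\]
and the same holds for $M_F$ with the product inverted. Replace each factor $P$ by $\exp(zP)$, with its own variable $|z|\le1$. Cauchy's formula recovers $P$ at the end. Treat the conjugated factors in the same way.

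For fixed values of the variables $y$ and $z$, the expectation in (i) or (ii) becomes an Euler product
\begin{equation}\label{EP}
\prod_{p\le Q^{\cL},\ p\nmid qR}\Big(1+\frac{b_pb_p'}p+\mathcal O(p^{-2})\Big),\qquad b_p=\sum_i\lambda_i(p)\ell_i(u_p),\quad b'_p=\sum_i\overline{\lambda_i}(p)\ell_i'(u_p),
\end{equation}
where $u_p=\log p/\cL$. Here $\ell_i(u)$ is a sum with one term $e^{-su}$, $-e^{-su}$ or $zv(u)$ for each unconjugated factor of type $A$, $M$ or $P$ twisted by $\lambda_i$. The function $\ell_i'$ is formed likewise from the conjugated factors.

Let $Y=2+\sum|y|$. Each $\ell=\ell_i$ or $\ell_i'$ satisfies $\ell(u)-\ell(0)\ll\min(1,Yu)$ and $\ell(u)\ll e^{-u}$. If $u_p$ is replaced by $0$, then $b_pb_p'$ becomes $0$ in case (i), and $-k^2|\lambda_1(p)-\lambda_2(p)|^2$ in case (ii). By Mertens' estimates, \eqref{EP} is therefore
\begin{equation}\label{Dom}
\ll Y^{\mathcal O(1)}\exp\Big(-k^2\sum_{p\le Q,\ p\nmid qR}\frac{|\lambda_1(p)-\lambda_2(p)|^2}p\Big).
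\end{equation}
The sum over $p$ is $(2+o(1))\log\log Q$. This proves (ii) for $k\ne0$.

Now let $k=0$. By \eqref{Dom} we may pass to the limit under the integrals. All the functions $\ell$ vanish at $0$, and each fixed Euler factor tends to $1$. Restoring the primes dividing $qR$ changes $\sum b_pb_p'/p$ by $o(1)$. Mertens' theorem in progressions and partial summation show that the terms containing $\lambda_1\overline{\lambda_2}(p)$ or its conjugate contribute $o(1)$, and that \eqref{EP} tends to
\[
\prod_i\exp\Big(\int_0^\infty\ell_i(u)\ell_i'(u)\frac{\dd u}u\Big).
\]
This proves (i). Since the limit factors over $i$, it also proves (ii).

For (iii), take $\ell=e^{-s_1u}-e^{-s_2u}+zv(u)$ and $\ell'=e^{-s_3u}-e^{-s_4u}$. By Frullani's integral, the limit is
\[
\Big(1+\frac{(s_1-s_2)(s_3-s_4)}{(s_1+s_3)(s_2+s_4)}\Big)\exp\Big(z\int v(u)(e^{-s_3u}-e^{-s_4u})\frac{\dd u}u\Big).
\]
The first factor is $\fB(e^{-s_1a-s_2t},e^{-s_3a-s_4t})$. Take the coefficients of $z^0$ and $z^1$, and integrate over the variables $y$.
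\end{proof}

The large sieve \cite[Theorem 7.13]{IK} shows that every Dirichlet polynomial $G(\theta)$ supported on integers $n\le Q^2$ coprime to $R$ satisfies
\begin{equation}\label{LS}
\langle|G(\theta)|^2\rangle\le10\|G\|_2^2.
\end{equation}
For a monomial with $k(G)=0$, Lemma \ref{Diag} with $q=1$ gives $\|G\|_2^2=[G,G]+o(1)$. Note that the resulting bound does not depend on $\Psi$.

\subsection{The Functional Equation}
\begin{lem}\label{FE}
Let $w$ be real and supported in $[-\frac1{10},\frac{11}{10}]$, let $w^*(u)=w(1-u)$, and let $M_F$ have length less than $\frac12$. Then for each $\psi\in\Psi$,
\[
\big\langle|A_w-\omega\overline{A_{w^*}}|^2|M_F|^2\big\rangle=o(1).
\]
\end{lem}

\begin{proof}
The conductor of $\theta$ is $\asymp Q$, so its functional equation can be written as
\[
L_R(\tfrac12+z,\theta)=\omega\,Q^{-z}\gamma_\theta(z)L_R(\tfrac12-z,\overline\theta).
\]
Here $\gamma_\theta$ is holomorphic for $\operatorname{Re}z<\frac12$ and of polynomial growth in vertical strips there, uniformly in $\chi$. Also $\gamma_\theta(0)=1$ and $|\gamma_\theta(it)|=1$, so $\gamma_\theta(it)-1\ll|t|$. Put $w^\sharp(s)=\int w(u)e^{su}\dd u$. Then
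\[
A_w=\frac1{2\pi i}\int_{(\cL)}w^\sharp(s)L_R(\tfrac12+s/\cL,\theta)\dd s.
\]
Moving to $\operatorname{Re}s=-\cL$ and expanding the dual series, we obtain
\[
A_w=\omega\sum_{(n,R)=1}\frac{\overline\theta(n)}{\sqrt n}\,w_\theta\Big(\frac{\log n}\cL\Big),\qquad w_\theta(u)=\frac1{2\pi i}\int_{(-\cL)}w^\sharp(s)e^{s(u-1)}\gamma_\theta(s/\cL)\dd s.
\]
Moving further left gives $w_\theta(u)\ll Q^{-A(u-11/10)}$. At negligible cost we may thus insert a smooth cutoff $\rho(u)$, equal to $1$ on $[0,\frac65]$ and supported in $[-1,\frac{13}{10}]$. Now move to $\operatorname{Re}s=0$. If $\gamma_\theta$ were $1$, the integral would equal $w^*(u)$. Hence, with $\rho_y(u)=\rho(u)e^{-iyu}$,
\[
|A_w-\omega\overline{A_{w^*}}|\ll\frac1\cL\int|y\,w^\sharp(iy)|\,|A_{\rho_y}|\dd y+Q^{-A}.
\]
By \eqref{Dom}, $\|A_{\rho_y}M_F\|_2\ll(1+|y|)^{\mathcal O(1)}$. The lemma follows from Minkowski's inequality and \eqref{LS}.
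\end{proof}

\section{An Asymptotic Large Sieve}\label{S4}
The aim of this section is the following estimate. We retain the notation $f,\lambda_1,\lambda_2$ of Section \ref{S3}. Fix $U\in C_c^\infty((0,\infty))$ supported in $(0,3]$, and a Dirichlet character $\xi$ whose modulus has the same prime factors as $R$.

\begin{lem}\label{ALS}
Let $(G,H)$ and $(G',H')$ be admissible. Put $\cD(\chi)=G(\lambda_1\chi)H(\lambda_2\chi)$, and define $\cD'$ similarly. Let $n_1,n_2$ be fixed integers, of either sign, dividing $R^\infty$. Then
\[
\sum_q\xi(q)U\Big(\frac qQ\Big)\frac q{\varphi(q)}\sums_{\chi\bmod q}\Big(\chi(n_1)\overline\chi(n_2)\cD(\chi)\overline{\cD'(\chi)}-\one_{n_1=n_2}\mathbf E\,\cD(f)\overline{\cD'(f)}\Big)\ll Q^2\cL^{-A}.
\]
\end{lem}

Results of this type, without the twists, originate in \cite{CIS1}. We argue with additive characters. This isolates the arithmetic input in a single integral over major arcs.

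\subsection{Reduction to the Major Arcs}
Given $N\ge1$, define
\[
\fM(Z)=\{\alpha\in\mathbb R/\mathbb Z:\ \|r\alpha\|\le Z/Q\ \text{ for some integer }1\le r\le ZN/Q\}.
\]

\begin{lem}\label{Minor}
Let $Z=Q^\kappa$ with $\kappa>0$ small and fixed, and let $1\le N'\le N\le Q^2/Z$. Let $a_n\ll Q^\varepsilon/\sqrt N$ be supported on $|n|\asymp N$, and let $b_n\ll Q^\varepsilon/\sqrt{N'}$ be supported on $|n|\asymp N'$. Put $S(\alpha)=\sum a_n\e(n\alpha)$. Then
\[
\sum_q\xi(q)U\Big(\frac qQ\Big)\frac q{\varphi(q)}\sums_{\chi\bmod q}\sum_{m\ne n}a_m\overline{b_n}\chi(m)\overline\chi(n)\ll Q^2\cL\|b\|_2\Big(\int_{\fM(Z)}|S|^2\Big)^{1/2}+\frac{Q^{2+\varepsilon}}{Z^{1/8}}.
\]
\end{lem}

\begin{proof}
We start from the identity
\begin{equation}\label{Orth}
\frac q{\varphi(q)}\sums_{\chi\bmod q}\chi(m)\overline\chi(n)=\sum_{\substack{q=e_1l,\ (e_1,l)=1\\e_2^2\mid l}}\mu(e_1)\mu(e_2)\frac{c_{e_1}(m)c_{e_1}(n)}{\varphi(e_1)}\one_{e_2\mid(m,n)}\,c_l(m-n).
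\end{equation}
Both sides are multiplicative in $q$. By orthogonality, the left side equals $c_p(m-n)-c_p(m)c_p(n)/(p-1)$ for $q=p$, and $c_q(m-n)(1-\one_{p\mid(m,n)})$ for $q=p^j$ with $j\ge2$. This proves \eqref{Orth}.

Expand $c_{e_1}(m)=\sum_{g\mid(e_1,m)}g\mu(e_1/g)$, and likewise $c_{e_1}(n)$. Our sum is then bounded by the sum, over squarefree $e=e_1e_2\ll Q$ and $g,g'\mid e_1$, of
\begin{equation}\label{Term}
\frac{gg'}{\varphi(e_1)}\bigg|\sum_{\substack{m\ne n\\ge_2\mid m,\ g'e_2\mid n}}a_m\overline{b_n}\,\mathcal K(m-n)\bigg|,\qquad\mathcal K(j)=\sum_lh(l)c_l(j),
\end{equation}
where $h(l)=\xi(l)U(e_1l/Q)\one_{(l,e_1)=1}\one_{e_2^2\mid l}$. Let $S_d(\alpha)=\sum_{d\mid n}a_n\e(n\alpha)$, define $S'_d$ similarly from $b$, and put $E=Z^{1/8}$.

\emph{The terms with $e>E$.} The additive large sieve, applied to the moduli $l/e_2\ll Q/e$, gives
\[
g^2\sum_l|h(l)|\sums_{j\bmod l}|S_{ge_2}(j/l)|^2\ll g^2e_2\Big(\frac{Q^2}{e^2}+\frac N{ge_2}\Big)\frac{Q^\varepsilon}{ge_2}\ll Q^\varepsilon e_1\Big(\frac{Q^2}{e^2}+\frac Ne\Big).
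\]
The same holds for $S'$. By Cauchy--Schwarz, \eqref{Term} with the terms $m=n$ restored is $\ll Q^\varepsilon(Q^2/e^2+N/e)$. Since $\mathcal K(0)\ll Q^2/e^2$, the restored terms contribute $\ll Q^{2+\varepsilon}/e^2$. The total over $e>E$ is $\ll Q^{2+\varepsilon}/E$.

\emph{The terms with $e\le E$.} Fix an even $V\in C_c^\infty(\mathbb R)$, equal to $1$ on a sufficiently long interval about $0$. The inner sum in \eqref{Term} equals
\begin{equation}\label{Circ}
\int_0^1S_{ge_2}(\alpha)\overline{S'_{g'e_2}(\alpha)}\big(\nu(\alpha)-\mathcal K(0)\big)\dd\alpha,
\end{equation}
where, by Poisson summation,
\[
\nu(\alpha)=\sum_j\mathcal K(j)V\Big(\frac jN\Big)\e(j\alpha)=N\sum_lh(l)\sum_{\substack{j\in\mathbb Z\\(j,l)=1}}\widehat V\Big(N\Big(\alpha-\frac jl\Big)\Big).
\]
The fractions $j/l$ are $\gg e^2/Q^2$ apart, so $\nu(\alpha)\ll N+Q^2/e^2\ll Q^2/e^2$.

For $d\le E$ we have $S_d(\alpha)=d^{-1}\sum_{j\bmod d}S(\alpha+j/d)$ and $\fM(E^7)+j/d\subset\fM(Z)$. Hence $\fM(E^7)$ contributes $\ll Q^2e^{-2}\|b\|_2(\int_{\fM(Z)}|S|^2)^{1/2}$ to \eqref{Circ}. The sum of $gg'/(\varphi(e_1)e^2)$ over all the parameters is $\ll\cL$, and we obtain the first term of the lemma.

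The sum of $gg'/\varphi(e_1)$ is $\ll E^2Q^\varepsilon$. It therefore remains to prove that
\begin{equation}\label{Flat}
\nu(\alpha)-\mathcal K(0)\ll Q^{2+\varepsilon}E^{-3}\qquad\text{for }\alpha\notin\fM(E^7).
\end{equation}
M\"obius inversion gives $\nu=\sum_t\mu(t)\nu_t$, where
\[
\nu_t(\alpha)=N\sum_dh(td)\sum_{j\in\mathbb Z}\widehat V\Big(N\Big(\alpha-\frac jd\Big)\Big)=\sum_{r\in\mathbb Z}\sum_dd\,h(td)V\Big(\frac{dr}N\Big)\e(dr\alpha).
\]
For $t\le E^3$ we use the second expression. The terms with $r=0$ sum to $\mathcal K(0)+\mathcal O(Q^2E^{-3})$. The other terms have $0<|r|\ll E^4N/Q$. As a function of $d$, their coefficient is the product of a weight that is smooth on the scale $Q/(e_1t)\ge Q/E^4$ and a function of some period $D\ll E^2$. By Poisson summation, the sum over $d$ is negligible unless $\|Dr\alpha\|\le E^7/Q$. This would place $\alpha$ in $\fM(E^7)$.

For $t>E^3$ we use the first expression. Only fractions with $|\alpha-j/d|\le Q^\varepsilon/N$ matter. If such a fraction has reduced denominator $d_0$, then $d_0\ll Q/E^3$. Also $d_0>E^3N/Q$, because $\alpha\notin\fM(E^7)$. Each fraction arises from $\ll Q\cL/d_0$ pairs $(t,d)$, and there are $\ll1+Q^\varepsilon D_0^2/N$ fractions with $D_0\le d_0<2D_0$. Such a dyadic range therefore contributes
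\[
\ll NQ^{1+\varepsilon}\Big(\frac1{D_0}+\frac{D_0}N\Big)\ll Q^{2+\varepsilon}E^{-3}.
\]
This proves \eqref{Flat}, and the lemma.
\end{proof}

\subsection{Lemmas on Dirichlet Polynomials}
Let $\cR(T)$ be the set of pairs $(\varrho,t)$ in which $\varrho$ is a primitive character of conductor $d$, $t$ is real, and $d\max(1,|t|)\le T$. Integration over $\cR(T)$ means summing over $\varrho$ and integrating over $t$. A \emph{block of size $Y$} is a sum
\[
\sum_{(n,h)=1}\frac{\beta(n)\lambda(n)}{n^{1/2+it}}V\Big(\frac nY\Big).
\]
Here $\lambda$ is a character, $h\le Q^2$, and $V$ is supported in a fixed compact subset of $(0,\infty)$ with $V^{(j)}\ll_j1$. The block has type $A$, $M$ or $P$ according as $\beta$ is $1$, $\mu$, or the indicator function of the primes.

\begin{lem}\label{Std}
For $T\ge2$ the following hold.
\begin{itemize}
\item[(i)] We have $\int_{\cR(T)}|\sum_{n\le Y}a_n\varrho(n)n^{-it}|^2\ll(T^2+Y)(\log T)\|a\|_2^2$.
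\item[(ii)] We have $\int_{\cR(T)}|L(\frac12+it,\varrho)|^8\ll T^{2+\varepsilon}$.
\item[(iii)] Fix $\lambda$ and $\eta>0$, and let $Q^\eta\ll Y\le Q$ and $|t|\le Q$. A block of type $M$ is $\ll\tau(h)^2Y^{1/2}\cL^{-A}$. So is a block of type $A$, if $\lambda$ is non-principal.
\end{itemize}
\end{lem}

\begin{proof}
These are standard. Part (i) is Gallagher's hybrid large sieve \cite{G}, applied to dyadic ranges of $d$. Part (ii) follows from (i) and the approximate functional equation, since the fourth power of a sum with $T^{1/2+\varepsilon}$ terms has $T^{2+\varepsilon}$ terms. For (iii), use Mellin inversion and move the contour to $\operatorname{Re}s=1-\cL^{-3/4}$, inside the Vinogradov--Korobov region \cite[Chapter 9]{Mo}.
\end{proof}

\begin{lem}\label{QRH}
No Dirichlet $L$-function has a zero with $\operatorname{Re}s>\frac78$. Consequently, if $\lambda$ is non-principal of modulus at most $Q^2$ and $Y,|t|\le Q$, then a block of type $P$ is $\ll Y^{3/8}Q^\varepsilon$.
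\end{lem}

\begin{proof}
For the first statement see \cite{O}, and also \cite{Liu}. The second follows from the explicit formula.
\end{proof}

\subsection{The Major Arcs}
Insert a smooth dyadic partition of unity into every factor of $\cD$. This writes $\cD(\chi)$ as a sum of $\cL^{\mathcal O(1)}$ polynomials $\sum a_n\chi(n)$. Each is supported on some range $n\asymp N$, with $a_n\ll\tau(n)^{\mathcal O(1)}/\sqrt N$.

\begin{lem}\label{Major}
Let $(G,H)$ be admissible, let $a_n$ be one of these sequences, and let $S(\alpha)=\sum a_n\e(n\alpha)$. If $\kappa>0$ is small enough in terms of $G,H$, and $Z=Q^\kappa$, then $\int_{\fM(Z)}|S|^2\ll\cL^{-A}$.
\end{lem}

\begin{proof}
Choose $0<\eta<x$ such that the strict inequalities in (A1)--(A3) hold with $\eta$ to spare, and let $\kappa\le\eta/10$. The set $\fM(Z)$ is covered by the arcs $|\alpha-j/r|\le Z/(rQ)$ with $(j,r)=1$ and $r\le ZN/Q$.

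\emph{Passing to characters.} Put $T_r=Z^2N/(rQ)$. For a sequence $y_n\ll Q$ supported on $n\asymp N$, we have
\begin{equation}\label{Gal}
\int_{|\alpha|\le Z/(rQ)}\Big|\sum y_n\e(n\alpha)\Big|^2\dd\alpha\ll\frac1N\int_{|t|\le T_r}\Big|\sum y_nn^{-it}\Big|^2\dd t+Q^{-A}.
\end{equation}
To see this, take a smooth cutoff $V(n/N)$ equal to $1$ on the support, and apply Mellin inversion to $V(n/N)\e(n\alpha)$. The range $|t|>T_r$ is negligible by integration by parts. Plancherel's theorem, for the Fourier and then the Mellin transform, gives \eqref{Gal}.

Split $S$ according to $g=(n,r)$, at the cost of a factor $\tau(r)$. Expand $\e(jn/r)$ in characters modulo $r/g$, and sum over $j$ by orthogonality. Write $r=gdl$, where $d$ is the conductor of the character. Its Gauss sum has modulus at most $\sqrt d$, so it receives a weight at most $gd/\varphi(dl)\ll\cL g/l$. Thus
\begin{equation}\label{ToChar}
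\int_{\fM(Z)}|S|^2\ll\cL\sum_{gl\le ZN/Q}\frac{\tau(g)\tau(l)}{gl}\cdot\frac1Y\int_{\cR(T)}\tau(d)\bigg|\sum_{(n,l)=1}\sqrt g\,a_{gn}\varrho(n)n^{-it}\bigg|^2+Q^{-A},
\end{equation}
where $Y=N/g$ and $T=Z^2Y/Q$. Note that $Q/Z\le Y\ll Q^{2-\eta}$.

The sequence $a$ is a convolution in variables $m_1,m_2,\dots$. When $g\mid m_1m_2\cdots$, put $g_1=(g,m_1)$, $g_2=(g/g_1,m_2)$, and so on. Then $m_i=g_im_i'$ with $(m_i',g_{i+1}g_{i+2}\cdots)=1$. Hence the last sum in \eqref{ToChar} is a bounded linear combination of $\tau(g)^{\mathcal O(1)}$ products $\Pi$ of blocks, with characters $\lambda_1\varrho$ or $\lambda_2\varrho$ and with $h\mid glR$. The types are unchanged, the sizes have not increased, and the product of the sizes is $\asymp Y$. A block of type $P$ either keeps its size or becomes a bounded constant, which we drop. It suffices to show that
\begin{equation}\label{Goal}
\int_{\cR(T)}\tau(d)|\Pi|^2\ll\tau(gl)^{\mathcal O(1)}Y\cL^{-A}.
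\end{equation}

\emph{The characters $\varrho=\overline{\lambda_1}$ and $\varrho=\overline{\lambda_2}$.} By (A2), the blocks of type $P$ and the blocks of type $A$ with principal character have total size $\ll Q^{1-\eta}$. There are at most four other blocks, and $Y\ge Q^{1-\eta/2}$. So one of these has size $Y_0$ with $Q^{\eta/8}\ll Y_0\ll Q^{1-\eta}$. Apply Lemma \ref{Std}(iii) to it, and the mean value theorem in $t$ to the product of all the remaining blocks. The result is
\[
\ll\tau(gl)^4\,Y_0\,\cL^{-A}(T+Y/Y_0),
\]
which is acceptable since $T\ll Y/Y_0$.

\emph{The other characters, when $\Pi$ has no block of type $P$.} Now $\lambda_1\varrho$ and $\lambda_2\varrho$ are non-principal. By Mellin inversion and Lemma \ref{Std}(ii), a block of type $A$ has eighth moment $\ll T^2Q^\varepsilon$ over these pairs $(\varrho,t)$. This use of the functional equation for the smaller moduli follows \cite{CIS2,CLMR}. By Lemma \ref{Std}(i) and (A1), a block of type $M$ has eighth moment $\ll(T^2+Q^{2-4\eta})Q^\varepsilon$. Both bounds also hold for an absent block, interpreted as $1$. H\"older's inequality gives the contribution
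\[
\ll Q^\varepsilon T(T+Q^{1-2\eta})\ll YZ^4Q^{\varepsilon-\eta}.
\]

\emph{The other characters, when $\Pi$ has a block of type $P$.} Its size $Y_0$ satisfies $Q^x\ll Y_0\ll Q^{2x}$. By (A3) we have $YY_0\ll Q^{2-\eta}$, and so $T^2\ll Y/Y_0$. Apply Lemma \ref{QRH} to this block and Lemma \ref{Std}(i) to the rest. The contribution is
\[
\ll Q^\varepsilon Y_0^{3/4}(T^2+Y/Y_0)\ll YQ^{\varepsilon-x/4}.
\]
This completes the proof of \eqref{Goal}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ALS}]
The polynomials $\cD$ and $\cD'$ are supported on positive integers $m,n$ coprime to $R$. Thus $n_1m=n_2n$ forces $n_1=n_2$ and $m=n$, and the subtracted term is exactly the diagonal. Decompose $\cD$ and $\cD'$ dyadically, dilate the sequences by $n_1$ and $n_2$, and apply Lemma \ref{Minor} to each pair. After conjugating if necessary, we may take $a$ to be the longer sequence. Dilation by $n_i$ replaces $S(\alpha)$ by $S(n_i\alpha)$, and
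\[
\int_{\fM(Z)}|S(n_i\alpha)|^2\dd\alpha\le\int_{\fM(Z^2)}|S(\alpha)|^2\dd\alpha.
\]
Since $\|b\|_2\ll\cL^{\mathcal O(1)}$, Lemma \ref{Major} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{T1}: Final Details}\label{S5}
\subsection{Proof of Lemma \ref{Key}}
Factor $\chi=\chi_0\chi_1$, where $\chi_0$ has conductor $q_0\mid R^\infty$ and $\chi_1$ has conductor $q_1$ coprime to $R$. Since $q_0\le B$, there are finitely many $\chi_0$, and we treat each separately. We have $\theta=\lambda\chi_1$, where $\lambda$ is the primitive character inducing $\chi_0\psi$. Distinct $\psi$ give distinct $\lambda$. Part (i) now follows from Lemma \ref{ALS}, with $\xi$ principal, and Lemma \ref{Diag}(i).

For (ii), let $\cY=\omega^kG\overline H$ and let $m$ be the asserted mean. Since $|\cY|=|GH|$ and $k(GH)=0$, \eqref{LS} gives
\begin{equation}\label{Same}
\langle|\cY(\theta)|^2\rangle\le10[GH,GH]+o(1).
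\end{equation}
Now let $\theta_1,\theta_2$ come from distinct $\psi_1,\psi_2$. Then
\begin{equation}\label{Swap}
\cY(\theta_1)\overline{\cY(\theta_2)}=\big(\omega(\theta_1)\overline{\omega(\theta_2)}\big)^k\cdot G(\theta_1)H(\theta_2)\cdot\overline{H(\theta_1)G(\theta_2)}.
\end{equation}
If $\lambda$ has conductor $r$, the factorization of Gauss sums gives
\[
\omega_0(\lambda\chi_1)=\omega_0(\lambda)\,\omega_0(\chi_1)\,\lambda(q_1)\,\chi_1(\lambda(-1)r).
\]
So $\omega_0(\chi_1)$ cancels from \eqref{Swap}. Expanding the Euler factors in the definition of $\omega$, we find that
\[
\big(\omega(\theta_1)\overline{\omega(\theta_2)}\big)^k=(\lambda_1\overline{\lambda_2})^k(q_1)\sum_{n_1,n_2\mid R^\infty}\beta_{n_1,n_2}\,\chi_1(n_1)\overline{\chi_1}(n_2),
\]
where $n_1,n_2$ may have either sign, and the coefficients are absolutely summable and independent of $\chi_1$ and $Q$. By \eqref{Same}, truncating this series changes the average of \eqref{Swap} by an arbitrarily small amount. We apply Lemma \ref{ALS} to each remaining term, and then Lemma \ref{Diag}(ii). This gives
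\begin{equation}\label{Diff}
\langle\cY(\theta_1)\overline{\cY(\theta_2)}\rangle=|m|^2\langle1\rangle+o(1).
\end{equation}
Finally, expand $\langle|\Ep(\cY-m)|^2\rangle$ as an average over pairs $\psi_1,\psi_2$. The pairs with $\psi_1\ne\psi_2$ contribute $o(1)$, by \eqref{Diff} and, when $k=0$, by part (i). By \eqref{Same}, the other pairs contribute $\mathcal O_{G,H}(1/K)$. \qed

\subsection{Decomposing the Central Value}
Fix an even integer $J\ge2/\delta$. Take an even smooth $w\ge0$, supported in $[-\frac23,\frac23]$, whose integer translates sum to $1$. For $0\le i\le J$, put $w_i(u)=w(Ju-i)$ and $A_i=A_{w_i}$. Then $w_i^*=w_{J-i}$.

A smooth character sum that is longer than its modulus by a power of $Q$ is negligible, by Poisson summation. Hence
\begin{equation}\label{Long}
L_R(\tfrac12,\theta)=A_{\widetilde w}(\theta)+\mathcal O(Q^{-100})
\end{equation}
for any fixed $\widetilde w\in C_c^\infty(\mathbb R)$ equal to $1$ near $[0,1]$. In particular, $X=\sum_iA_iM_{F_1}$ up to an error that we may ignore.

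By a \emph{piece} we mean $A_iM_F$ or its conjugate, where $M_F$ has length at most $\frac12-\delta$. The piece is \emph{regular} if $|i/J-\frac12|\ge20x$, or if $M_F$ has length at most $\frac12-20x$. To \emph{reflect} a piece is to replace $A_i$ by $\omega\overline{A_{J-i}}$, or $\overline{A_i}$ by $\overline\omega A_{J-i}$.

\begin{lem}\label{Pieces}
A product of at most two pieces is stable. It remains stable after multiplication by at most six factors $P$ or $\overline P$, unless it contains two pieces neither of which is regular.
\end{lem}

\begin{proof}
By Lemma \ref{FE}, \eqref{LS} and Cauchy--Schwarz, a reflection changes such a product by $o(1)$ in mean absolute value. After any reflections the product has the form $\omega^kG\overline H$, with $k=k(G)=-k(H)$. By Lemma \ref{Key}, it suffices to make $(G,H)$ admissible. Condition (A1) is clear.

First reflect so that every index is at most $J/2$. This suffices if there are fewer than two pieces. Otherwise let $i\le j$ be the indices. If both $A$-factors lie in the same monomial and $i+j>(1-14x)J$, reflect the one with index $j$ again. They then lie in different monomials and have indices at most $(\frac12+7x)J$. In every case the $A$-factors of either monomial have total length at most $1-13x$. The $P$-factors have total length at most $12x$, so (A2) holds.

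The final indices have sum at most $J$. So the $A$- and $M$-factors have total length at most $1+2/J+1-2\delta<2$. Suppose that one piece is regular. Then either its $M$-factor has length at most $\frac12-20x$, or $i+j\le(1-20x)J$ and there was no second reflection. In both cases this total length is at most $2-19x$, and it stays below $2-2x$ when the $P$-factors are included. Thus (A3) holds.
\end{proof}

\subsection{Evaluating the Means}
Put $x_1=\int v(u)\dd u$, so that $x\le x_1\le2x$.

\begin{lem}\label{Means}
We have
\begin{align*}
\langle\Ep|X|^2\rangle/\langle1\rangle&=3+\mathcal O(\delta)+\mathcal O_x(K^{-1/2}),\\
\langle\Ep|X|^2P\rangle/\langle1\rangle&=4x_1+\mathcal O(\delta)+\mathcal O_x(K^{-1/2}).
\end{align*}
\end{lem}

\begin{proof}
Write $F=F_1$, and let $\sigma\in\{0,1\}$. Reflecting both pieces turns $A_i\overline{A_j}$ into $A_{J-j}\overline{A_{J-i}}$. We may therefore replace $|X|^2P^\sigma$ by
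\[
\sum_{i,j}c_{ij}\,A_iM_FP^\sigma\cdot\overline{A_jM_F},
\]
where $c_{ij}$ is $2$, $1$ or $0$ according as $i+j$ is less than, equal to or greater than $J$.

If $\max(i,j)\le3J/4$, then Lemma \ref{Key}(i) shows that the normalized average of the term is $[A_iM_FP^\sigma,A_jM_F]+o(1)$. If $\max(i,j)>3J/4$ and $c_{ij}\ne0$, then reflecting the larger index gives an admissible pair with $k=\pm1$, so the term is stable with mean $0$. In this case the bracket is also $0$, by Lemma \ref{Diag}(iii) and the supports of $w_i,w_j$. It remains to sum the brackets.

Let $\Omega(a,b)=\sum c_{ij}w_i(a)w_j(b)$. For $a,b\ge0$, this function is symmetric, equals $2$ when $a+b\le1-2/J$, and vanishes when $a+b\ge1+2/J$. On $[0,1]^2$ it satisfies $\Omega(a,b)+\Omega(1-b,1-a)=2$. For $0\le u\le2x$, integration along the line $b=a+u$, $a\ge0$, therefore gives
\[
\int\Omega\dd a=1-u,\qquad\int(\Omega_a+\Omega_b)\dd a=-2,\qquad\int\Omega_{ab}\dd a=0.
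\]
When $u=0$, symmetry also gives $\int\Omega_a\dd a=\int\Omega_b\dd a=-1$. Put
\[
I(u,u')=\sum_{i,j}c_{ij}\,\fB\big(w_i(a)F(t),\,w_j(a+u)F(t+u')\big).
\]
Expanding $\fB$ and using $\int_0^\infty FF'=-\frac12$, we obtain
\begin{align*}
I(u,0)&=2+2\int_0^\infty FF'+(1-u)\int_0^\infty F'^2=3-2u+\mathcal O(\delta),\\
I(0,u)&=2F(u)+\int_0^\infty\big(F(t)F(t+u)\big)'\dd t+\int_0^\infty F'(t)F'(t+u)\dd t=3-6u+\mathcal O(\delta).
\end{align*}
By Lemma \ref{Diag}(iii), the two required sums are $I(0,0)$ and $\int v(u)(I(u,0)-I(0,u))\dd u/u$. The lemma follows.
\end{proof}

The means of products containing no conjugates are easier to find. Consider a stable product of unconjugated pieces and factors $P$, as in Lemma \ref{Pieces}. If a reflection survives in the proof of that lemma, then $k>0$ and the mean is $0$. Otherwise $H=1$, and the mean $[G,1]$ is the constant term of $G$. The constant term is non-zero only if all the indices are $0$ and no $P$ occurs, and in that case nothing is reflected. Hence
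\begin{equation}\label{Hol}
\text{the mean of such a product equals its constant term.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{Pieces}, the functions $X$, $X^2$ and $|X|^2$ are stable. By \eqref{Hol} we have $m(X)=m(X^2)=1$. By Lemma \ref{Means} and \eqref{Glob} we have $m(|X|^2)=3+\mathcal O(\delta)$. Thus $W^2$ is stable, and
\begin{equation}\label{Half}
m(W^2)=1-\operatorname{Re}m(X)+\tfrac18\operatorname{Re}m(X^2)+\tfrac18m(|X|^2)=\tfrac12+\mathcal O(\delta).
\end{equation}
By \eqref{Cheb}, $\Ep W^2\le\frac12+\mathcal O(\delta)$ outside a set of characters $\chi$ of measure $\mathcal O_x(1/K)$. Choosing $x$ small in terms of $\varepsilon$ proves the theorem. No $P$-factor has been used, and so neither has Lemma \ref{QRH}.
\end{proof}

\section{Proofs of Theorems \ref{T2} and \ref{T3}}\label{S6}
If close to half of the central values in $\chi\Psi$ vanish, then \eqref{Half} forces $W$ to be small on the other half. So $WX$ is small on the whole family. We contradict this by correlating $WX$ with $P$, after removing the terms to which Lemma \ref{Pieces} does not apply.

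\subsection{Removing the Irregular Pieces}
Fix a smooth $\rho$ with $\one_{[-20,20]}\le\rho\le\one_{[-21,21]}$, and put
\[
\rho_i=\rho\Big(\frac{i/J-1/2}x\Big),\qquad w_c=\sum_i\rho_iw_i,\qquad F_c(t)=F_1(t)\rho\Big(\frac{t-1/2}x\Big).
\]
Define
\[
X_c=A_{w_c}M_{F_c},\quad X_0=X-X_c,\quad W_c=-\tfrac14(X_c+\overline{X_c}),\quad\Gamma=(WX-W_cX_c)P.
\]

\begin{lem}\label{Corner}
The functions $|X_c|^2$, $(1+|X_0|^2)|P|^6$ and $\Gamma$ are stable. With absolute implied constants,
\[
m(|X_c|^2)\ll x^2,\qquad m\big((1+|X_0|^2)|P|^6\big)\ll x^{-3},\qquad m(\Gamma)=-x_1+\mathcal O(x^{3/2}).
\]
\end{lem}

\begin{proof}
Up to a negligible error, $X_0=\sum_iA_iM_{F_1-F_c}+\sum_i(1-\rho_i)A_iM_{F_c}$ is a combination of regular pieces. Also
\begin{equation}\label{Gam}
\Gamma=XP-\tfrac14X_0(X+X_c)P-\tfrac14(|X|^2-|X_c|^2)P,
\end{equation}
and $|X|^2-|X_c|^2=X_0\overline X+X_c\overline{X_0}$. So all three functions, and each term of \eqref{Gam}, are stable by Lemma \ref{Pieces}.

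We have $w_c\ll1$, $w_c'\ll1/x$, $F_c\ll x$ and $F_c'\ll1$. Both weights are supported within $\mathcal O(x)$ of $\frac12$. Lemma \ref{Diag}(iii) thus gives $\|X_c\|_2\ll x$. Next use \eqref{Long} with a weight $\widetilde w$ that is independent of $x$ and supported in $[-1,\frac65]$. This represents $X_0$, up to a negligible error, by a polynomial of length at most $\frac{17}{10}$ with $\|X_0\|_2\ll1$.

An integer up to $Q^2$ has at most $2/x$ prime factors that are at least $Q^x$, and $\|P\|_2\ll1$. Applying Cauchy--Schwarz to each coefficient, we find that $\|GP\|_2\ll x^{-1/2}\|G\|_2$ for any polynomial $G$ such that $GP$ has length at most $2$. By \eqref{LS} it follows that
\[
\langle|X_c|^2\rangle\ll x^2,\qquad\langle|X_c|^2|P|\rangle\ll x^{3/2},\qquad\langle(1+|X_0|^2)|P|^6\rangle\ll x^{-3}.
\]
With \eqref{Glob}, this proves the first two estimates. The first two terms of \eqref{Gam} have mean $0$ by \eqref{Hol}. By Lemma \ref{Means}, the last display and \eqref{Glob}, the third term has mean $-x_1+\mathcal O(x^{3/2})$.
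\end{proof}

\subsection{Final Details}
\begin{proof}[Proof of Theorem \ref{T2}]
By \eqref{Cheb}, outside a set of $\chi$ of measure $\mathcal O_x(1/K)$, the averages $\Ep$ of $W^2$, of $|X|^2$, and of the three functions in Lemma \ref{Corner} are all within $\delta$ of their means. Fix such a $\chi$. For small $x$ we then have
\begin{equation}\label{Big}
|\Ep\Gamma|\ge x/2.
\end{equation}
Suppose that $L(\frac12,\chi\psi)=0$ for a proportion at least $\frac12-x^4$ of the $\psi\in\Psi$. Let $W_*=|W|$ where the central value is non-zero, and $W_*=0$ elsewhere. Since $W=1$ where the central value vanishes, \eqref{Half} gives
\[
\Ep W_*^2\ll x^4.
\]
We use two pointwise bounds:
\begin{align}
|WX-W_cX_c|&\le W_*|X|+|X_c|^2,\label{B1}\\
|WX-W_cX_c|&\le(W_*+|X_c|)(1+|X_0|).\label{B2}
\end{align}
The first is clear. For the second, if the central value vanishes then $X=0$ and $X_c=-X_0$, so the left side is at most $|X_c||X_0|$. Otherwise we use the identity $WX-W_cX_c=WX_0+(1-\frac12\operatorname{Re}X_0)X_c$.

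Where $|P|\le x^{-5/6}$, we apply \eqref{B1}. Elsewhere we apply \eqref{B2}, together with $|P|\le x^{5/3}|P|^3$. By Cauchy--Schwarz and Lemma \ref{Corner},
\begin{align*}
\Ep|\Gamma|&\ll x^{-5/6}\Big((\Ep W_*^2)^{1/2}(\Ep|X|^2)^{1/2}+\Ep|X_c|^2\Big)\\
&\qquad+x^{5/3}\big(\Ep(W_*^2+|X_c|^2)\big)^{1/2}\big(\Ep(1+|X_0|^2)|P|^6\big)^{1/2}\\
&\ll x^{-5/6}\cdot x^2+x^{5/3}\cdot x\cdot x^{-3/2}\ll x^{7/6}.
\end{align*}
The implied constant is absolute, so this contradicts \eqref{Big} once $x$ is a sufficiently small absolute constant. The theorem follows with $c=x^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Call $q\not\equiv2\bmod4$ \emph{deficient} if its non-vanishing proportion is less than $\frac12+\frac c2$. It suffices to show that $o(Q)$ moduli in $(Q,2Q]$ are deficient. Let $\eta>0$ be small.

For $q\not\equiv2\bmod4$ we have $\varphi^*(q)/q\gg(\varphi(q)/q)^2$, and $q/\varphi(q)$ has bounded mean. So we may discard the $\mathcal O(\sqrt\eta\,Q)$ such moduli with $\varphi^*(q)<\eta q$. Since $\sum1/p$ diverges, there is a finite set $\mathcal P$ of primes exceeding $\eta^{-2}$ such that all but $\mathcal O(\eta Q)$ moduli are exactly divisible by some $p\in\mathcal P$.

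Fix $p\in\mathcal P$, and let $\Psi$ consist of the $p-2$ primitive characters modulo $p$. Let $q=pq_1$ be one of the remaining moduli, with $p\nmid q_1$. The primitive characters modulo $q$ form the disjoint union of the families $\chi\Psi$, with $\chi$ primitive modulo $q_1$. If $q$ is deficient, then at least $\frac c2\varphi^*(q_1)\gg\eta Q/p$ of these $\chi$ are exceptional in Theorem \ref{T2}. That theorem allows only $\mathcal O(Q^2/p^3)$ exceptional characters of conductor at most $2Q/p$. Hence $\mathcal O(Q/(\eta p^2))$ such moduli are deficient.

Summing over $p\in\mathcal P$, we find $\mathcal O(\sqrt\eta\,Q)$ deficient moduli in all. Since $\eta$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
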